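\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1.08in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\LL}{\mathbb L}
\newcommand{\Gam}{\Gamma}
\newcommand{\Lam}{\Lambda}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\be}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\numberwithin{equation}{section}

\title[Odd frequencies: existence and sharp dimension]{Odd-frequency free boundary points in the Signorini problem:\\ existence and sharp dimension}
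\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fern\'andez-Real recently constructed a free boundary point of frequency $3$ for the Signorini problem. We show that every odd frequency $2m+1\geq3$ occurs on the free boundary in $\R^{n+1}$, $n\geq2$, and we determine exactly which homogeneous solutions are blow-ups at such points. We also prove that these points are covered by countably many Lipschitz graphs of dimension $n-2$, and that in $\R^3$ those of a given frequency are isolated. The dimension $n-2$ is optimal for every $m$. The upper bound rests on a unique continuation theorem.
\end{abstract}

\maketitle

\section{Introduction}

In the Signorini problem, or thin obstacle problem, a harmonic function is constrained to be nonnegative on a hyperplane. It is a basic model of unilateral contact, and the local form of the obstacle problem for the half-Laplacian. We refer to \cite{PSU12,Fer22} for its history and its regularity theory. This paper concerns the free boundary points at which a solution vanishes to odd order.

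\subsection{The Signorini problem}
We write $X=(x,y)\in\R^n\times\R$ and identify $x$ with $(x,0)$. For a ball $B$ centered on the thin space $\{y=0\}$, we set $B^+:=B\cap\{y>0\}$ and $B':=B\cap\{y=0\}$. A \emph{solution} in $B$ is a continuous function $u$, even in $y$, such that
\begin{equation}\label{eq:signorini}
 \Delta u=0\quad\text{in }B^+,\qquad u\geq0,\quad\partial_yu\leq0,\quad u\,\partial_yu=0\quad\text{on }B'.
\end{equation}
Here $\partial_y$ is taken from above, and we call $-\partial_yu(\cdot,0)$ the \emph{pressure} of $u$. The \emph{contact set} is $\Lam(u):=\{x\in B':u(x)=0\}$, and the \emph{free boundary} $\Gam(u)$ is its boundary relative to $B'$.

\subsection{The free boundary}
The \emph{frequency} of a contact point $x_\circ$ is the limit as $r\downarrow0$ of the nondecreasing function
\[
 N(r,u,x_\circ):=\frac{r\int_{B_r(x_\circ)}|\nabla u|^2}{\int_{\partial B_r(x_\circ)}u^2};
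\]
see \cite{ACS08}. Let $\Gam_\kappa(u)$ be the set of free boundary points with frequency $\kappa$. By \cite{FS18,KW13}, the free boundary is $(n-1)$-rectifiable, and outside a set of Hausdorff dimension at most $n-2$ it is the union of
\[
 \Gam_{\rm half}(u):=\bigcup_{m\geq1}\Gam_{2m-\frac12}(u),\qquad
 \Gam_{\rm even}(u):=\bigcup_{m\geq1}\Gam_{2m}(u),\qquad
 \Gam_{\rm odd}(u):=\bigcup_{m\geq1}\Gam_{2m+1}(u).
\]
Explicit two-dimensional solutions show that the first two sets can have dimension $n-1$. To describe the third, given a polynomial $g$ on $\R^n$ we put
\[
 E[g]:=-\sum_{j\geq0}\frac{(-1)^j|y|^{2j+1}}{(2j+1)!}\,\Delta^jg(x).
\]
This function is harmonic in $\{y>0\}$, vanishes on the thin space, and has pressure $g$. The following is known.
\begin{itemize}
\item The $(2m+1)$-homogeneous solutions are the functions $E[g]$, with $g\geq0$ a homogeneous polynomial of degree $2m$, and blow-ups at points of frequency $2m+1$ are unique \cite{FRS20}. The convergence has an algebraic rate, and these points lie on countably many $C^{1,\alpha}$ manifolds of dimension at most $n-1$ \cite{SY23,CV25}.
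\item If $n=1$, then $\Gam_{\rm odd}(u)=\emptyset$ \cite{GP09}. For $n\geq2$, the existence of odd-frequency free boundary points was asked in \cite[Question~Q2]{FR21}. The first example is due to Fern\'andez-Real \cite{Fer26}. It has frequency $3$, and its blow-up is a multiple of $E[x_1^2]$.
\end{itemize}
To our knowledge, no free boundary point of frequency $5,7,\dots$ was known, and $n-1$ was the best bound on the dimension of $\Gam_{\rm odd}(u)$.

\subsection{Main results}
Our first result settles the existence question for all odd frequencies and all profiles.

\begin{theorem}\label{thm:existence}
Let $n\geq2$, $m\geq1$, and let $P$ be a nonzero $(2m+1)$-homogeneous solution in $\R^{n+1}$. The following are equivalent.
\begin{enumerate}
\item[(i)] There is a solution $u$ in $B_1$ with $0\in\Gam(u)$ and $r^{-2m-1}u(r\,\cdot\,)\to P$ locally uniformly as $r\downarrow0$.
\item[(ii)] The pressure of $P$ vanishes at some point of $\partial B_1'$.
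\end{enumerate}
In particular, taking $P=E[x_1^{2m}]$, there are free boundary points of frequency $2m+1$.
\end{theorem}

The implication (i)$\Rightarrow$(ii) is known (see \cite{SY23,Fer26}); the new part is the converse. Savin and Yu stratify the contact points of frequency $2m+1$ by the dimension $j\in\{0,\dots,n-1\}$ of the invariant subspace of the blow-up. They note that the stratum with $m=1$ and $j=0$ misses the free boundary, and they leave the other strata open (see the remark after \cite[Theorem~1.2]{SY23}). All the others can meet the free boundary: apply Theorem~\ref{thm:existence} with pressure $(x_1^2+\dots+x_{n-j}^2)^m$ if $j\geq1$, and $x_1^2|x|^{2m-2}$ if $j=0$ and $m\geq2$.

Our second result gives the optimal bound on the dimension of $\Gam_{\rm odd}(u)$.

\begin{theorem}\label{thm:size}
Let $n\geq2$, and let $u$ be a solution in $B_1\subset\R^{n+1}$. Then $\Gam_{\rm odd}(u)$ is contained in a countable union of $(n-2)$-dimensional Lipschitz graphs. If $n=2$, then for every $m\geq1$ each point of $\Gam_{2m+1}(u)$ is isolated in $\Gam_{2m+1}(u)$.
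\end{theorem}

The dimension is optimal for all $n$ and $m$. Indeed, extend a solution given by Theorem~\ref{thm:existence} in $\R^3$ constantly in $x_3,\dots,x_n$; then $\Gam_{2m+1}(u)\supset B_1'\cap\{x_1=x_2=0\}$. The theorem is false for contact points, since $E[x_1^{2m}]$ has frequency $2m+1$ on the whole hyperplane $\{x_1=0\}$ of the thin space. We do not prove that $\Gam_{2m+1}(u)$ has locally finite $\mathcal H^{n-2}$ measure when $n\geq3$, nor do we exclude that it accumulates at points of higher frequency.

Together with \cite{FS18,KW13}, Theorem~\ref{thm:size} removes the odd frequencies from the top-dimensional part of the free boundary.

\begin{corollary}
For every solution $u$, the set $\Gam(u)\setminus\big(\Gam_{\rm half}(u)\cup\Gam_{\rm even}(u)\big)$ has Hausdorff dimension at most $n-2$.
\end{corollary}

The main step towards Theorem~\ref{thm:size} is the following unique continuation property. We call a real polynomial $\psi$ on $\R^n$ \emph{admissible} if $\psi=x_1+O(|x|^2)$. Then $E[\psi^{2m}]$ is a solution whose frequency is $2m+1$ along the curved hypersurface $\{\psi=0\}$, near the origin.

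\begin{theorem}\label{thm:uc}
Let $n\geq2$, $m\geq1$, and let $u$ be a solution in $B_1$. Suppose that for every $k\in\mathbb N$ there is an admissible polynomial $\psi_k$ with
\[
 u=E[\psi_k^{2m}]+O(|X|^k)\quad\text{as }X\to0.
\]
Then $u=0$ in $B_s'$ for some $s>0$.
\end{theorem}

\subsection{Idea of the proofs}
Everything is based on a superlinear estimate (Lemma~\ref{lem:gain}): if $u\leq P+\eps$, with $P$ as above, then $u\leq C\eps^{1+\beta}$ on the thin space. It follows from a barrier argument of the type used in \cite[Appendix~B]{FRS20} and \cite[Section~2]{SY23}, and from the smallness of the sublevel sets of the pressure.

For Theorem~\ref{thm:existence} we keep two ideas of \cite{Fer26}. Finitely many parameters in the boundary datum are tuned to produce the desired frequency, and a higher-order term with the wrong sign rules out interior contact. In \cite{Fer26} two parameters are chosen by comparison and continuity, with the help of monotone moments. Here all the Taylor coefficients up to order $2m+2$ are fixed at once by Brouwer's theorem. We truncate the trace of the solution to make the fixed point map well defined, and the superlinear estimate shows that the truncation is inactive.

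For Theorem~\ref{thm:size}, the difficult points are those with blow-up $E[x_1^{2m}]$. There we compare $u$ with the solutions $E[\psi^{2m}]$, following the polynomial Ans\"atze of \cite{FRS20,FZ21} for the classical obstacle problem. If the expansion fails at a finite order, the first obstruction is a polynomial, and it confines the nearby points of the same frequency. The case in which it never fails is excluded by Theorem~\ref{thm:uc}.

To prove Theorem~\ref{thm:uc}, we approximate $u$ by harmonic functions vanishing on the thin space. We measure how far their pressure is from having a zero of order $2m$ along a complex hypersurface. This \emph{defect} satisfies an almost sharp three-ball inequality, and the approximation error is superlinear in it, much as for Almgren's center manifold \cite{Alm00}. As a result, the defect either vanishes at some scale or decays at most polynomially.

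\subsection{Use of AI}
The arguments and the text of this manuscript were produced by an AI model. No proof relies on numerical computation.

\subsection{Organization of the paper}
Section~\ref{sec:prelim} collects known facts and proves the superlinear estimate. Theorems~\ref{thm:existence}, \ref{thm:uc} and~\ref{thm:size} are proved in Sections~\ref{sec:existence}, \ref{sec:uc} and~\ref{sec:size}, respectively. Appendix~\ref{app} proves two classical lemmas on harmonic functions.

\section{Preliminaries}\label{sec:prelim}

Throughout the paper $n\geq2$ and $m\geq1$ are fixed, and
\[
 \kappa:=2m+1,\qquad\beta:=\frac1{4m(n+1)}.
\]
Real balls are centered on the thin space, and functions on $B^+$ are extended evenly in $y$.

\subsection{Solutions}
A \emph{supersolution} in $B$ is a continuous superharmonic function that is nonnegative on $B'$. Solutions are supersolutions, and they are harmonic outside their contact set. Hence, if $u$ is a solution and $w$ is a supersolution, then $(u-w)_+$ is subharmonic. This gives the comparison principle, and shows that $|u|$ is subharmonic.

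For every continuous even datum on $\partial B$ that is nonnegative on $\partial B'$, there is a unique solution in $C(\overline B)$ with these boundary values; see \cite[Section~3]{Fer22}. By comparison, it depends continuously on the datum in the uniform norm. Moreover, $\|u\|_{C^{1,1/2}(\overline{B_{1/2}^+})}\leq C\|u\|_{L^\infty(B_1)}$ by \cite{AC04}. Thus locally bounded families of solutions are precompact for local $C^1$ convergence in $\{y\geq0\}$.

\subsection{Almgren's frequency}
We recall from \cite{ACS08} that
\[
 \frac{d}{dr}\log\Big(r^{-n}\int_{\partial B_r(x_\circ)}u^2\Big)=\frac2r\,N(r,u,x_\circ),
\]
and that $N(\cdot,u,0)\equiv\kappa$ implies that $u$ is $\kappa$-homogeneous. In particular, if $x_\circ$ has frequency at least $\kappa$, then
\begin{equation}\label{eq:growth}
 |u(X)|\leq C\|u\|_{L^\infty(B_R(x_\circ))}\big(|X-x_\circ|/R\big)^\kappa\quad\text{in }B_R(x_\circ).
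\end{equation}
We will use the following result.

\begin{theorem}[{\cite[Lemma~5.1]{FRS20}, \cite[Theorem~1.1]{SY23}}]\label{thm:known}
Every $\kappa$-homogeneous solution has the form $E[g]$, with $g\geq0$ a homogeneous polynomial of degree $2m$. If $u$ is a solution and $0$ is a contact point of frequency $\kappa$, then $u=P+O(|X|^{\kappa+\alpha})$ for some $\alpha>0$ and some $\kappa$-homogeneous solution $P$.
\end{theorem}

Here $P\neq0$, since otherwise the frequency would be at least $\kappa+\alpha$.

\subsection{Functions with full contact}
Let $\cF(B)$ be the space of continuous even functions in $B$ that are harmonic in $B^+$ and vanish on $B'$. The odd reflection of $h\in\cF(B)$ is harmonic in $B$, so the pressure of $h$ is real analytic. If this pressure is nonnegative, then $h$ is a solution.

Let $w$ be bounded, continuous and even in $B$, and harmonic in $B^+$. Subtracting from $w$ the half-space Poisson integral of $w\mathbf 1_{B'}$, we obtain a function
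\begin{equation}\label{eq:replacement}
 h\in\cF(B)\qquad\text{with}\qquad|w-h|\leq\sup_{B'}|w|\quad\text{in }B.
\end{equation}
This gives the following pointwise Schauder estimate, proved in the Appendix.

\begin{lemma}\label{lem:taylor}
Let $\lambda>1$ be a non-integer. Let $w$ be continuous and even in $B_1$ and harmonic in $B_1^+$, with $|w|\leq A$ in $B_1$ and $|w(x)|\leq A|x|^\lambda$ on $B_1'$. Then there is a unique polynomial $T$ on $\R^n$ of degree less than $\lambda-1$ such that $w-E[T]=O(|X|^\lambda)$. Its coefficients are bounded by $CA$, and $|w-E[T]|\leq CA|X|^\lambda$ in $B_1$, where $C=C(n,\lambda)$.
\end{lemma}

\subsection{A superlinear estimate}
For $\rho>0$ we consider the barrier
\[
 b_\rho(X):=\rho^{-2}\big(|x|^2-ny^2\big)+(n+1)\rho^{-1}|y|.
\]
It is harmonic in $\{y>0\}$ and nonnegative on the thin space, and its pressure is $-(n+1)/\rho$. Moreover, $b_\rho(0)=0$ and $b_\rho\geq1$ on $\partial B_\rho$.

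\begin{lemma}\label{lem:density}
Let $u$ be a solution in $B_d$, and let $h\in\cF(B_d)$ have nonnegative pressure. If $u\leq h+\eps$ in $B_d$ and $|\{u>0\}\cap B_{d/2}'|\leq\mu d^n$, then
\[
 u(0)\leq C(n)\,\mu^{\frac1{n+1}}\eps.
\]
\end{lemma}

\begin{proof}
We may assume that $d=\eps=1$ and $0<\mu<2^{-n-1}$. The function $v:=(u-h)_+$ is subharmonic, it is at most $1$, and it equals $u$ on $B_1'$. Let $V$ be the half-space Poisson integral of the indicator function of the relatively open set $\{u>0\}\cap B_{1/2}'$. By the maximum principle, $v\leq b_{1/2}+V$ in $B_{1/2}^+$. Since $\int_{\R^n}V(x,y)\,dx\leq\mu$ for every $y>0$, the mean value inequality in $B_\rho$ gives
\[
 u(0)=v(0)\leq C\big(\rho+\mu\rho^{-n}\big)\qquad\text{for }\rho\leq\tfrac12.
\]
We choose $\rho=\mu^{1/(n+1)}$.
\end{proof}

\begin{lemma}\label{lem:gain}
Let $d\in(0,1]$, and let $u$ be a solution in $B_d$. Suppose that the pressure $g$ of $h\in\cF(B_d)$ satisfies
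\[
 g\geq0,\qquad|\nabla g|\leq L,\qquad\partial_{\be}^{2m}g\geq1/L\qquad\text{in }B_d',
\]
for some $L>0$ and some unit vector $\be\in\R^n$. If $u\leq h+\eps$ in $B_d$, then
\[
 u(0)\leq C(n,m,L)\,d^{-1}\eps^{1+\beta}.
\]
\end{lemma}

\begin{proof}
If $\eps\geq d^2/16$, the claim follows from $u(0)\leq\eps$. Otherwise, let $\rho:=\sqrt\eps<d/4$. Suppose that $x_\circ\in B_{d/2}'$ and $g(x_\circ)\geq(L+n+1)\rho$. Then $g\geq(n+1)\eps/\rho$ in $B_\rho'(x_\circ)$. Hence $h+\eps b_\rho(\cdot-x_\circ)$ is a supersolution in $B_\rho(x_\circ)$, and it lies above $u$ on the boundary. By comparison, $u(x_\circ)=0$. Therefore
\[
 \{u>0\}\cap B_{d/2}'\subset S:=\{x\in B_d':g(x)<(L+n+1)\rho\}.
\]
If a line parallel to $\be$ meets $S$ in a set of length $\ell>0$, then this set contains $2m+1$ points at mutual distance at least $\ell/(2m+1)$. The divided difference of $g$ at these points is at most $C\rho\,\ell^{-2m}$ and at least $1/((2m)!L)$. Thus $\ell\leq C\eps^{1/(4m)}$, and Lemma~\ref{lem:density} applies with $\mu=Cd^{-1}\eps^{1/(4m)}$.
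\end{proof}

\section{Construction of free boundary points}\label{sec:existence}

Let $P=E[g_0]$ be a nonzero $\kappa$-homogeneous solution. If $g_0(\be)>0$, then $\partial_\be^{2m}g_0$ is a positive constant. Hence Lemma~\ref{lem:gain} applies in $B_1$ to $h=P(x_\circ+\cdot)$, uniformly for $|x_\circ|\leq1$. We show that the next term in the expansion of a solution can be prescribed, whatever its sign.

\begin{proposition}\label{prop:jet}
Let $q$ be a homogeneous polynomial on $\R^n$ of degree $2m+1$. For every sufficiently small $\tau>0$ there is a solution $u$ in $B_1$ with
\[
 u=P+\tau E[q]+O(|X|^{\kappa+1+\beta}).
\]
\end{proposition}

\begin{proof}
Let $\lambda:=\kappa+1+\beta$, and let $\cV$ be the space of polynomials on $\R^n$ of degree at most $2m+1$, with a fixed norm. The constants below depend only on $n$, $m$, $P$ and $q$.

\smallskip\noindent\emph{Step 1: a fixed point.}
For $T\in\cV$, let $p_T:=E[g_0+\tau q+T]$, and let $u_T$ be the solution in $B_1$ with boundary values $p_T$. Let $w_T\in C(\overline{B_1^+})$ be the harmonic function in $B_1^+$ with
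\[
 w_T=\min\{u_T,\tau|x|^\lambda\}\quad\text{on }B_1',\qquad w_T=0\quad\text{on }\partial B_1\cap\{y\geq0\}.
\]
These data are continuous, because $u_T=0$ on $\partial B_1'$. We have $0\leq w_T\leq\tau$, so Lemma~\ref{lem:taylor} gives a unique $S(T)\in\cV$ with
\begin{equation}\label{eq:S}
 |S(T)|\leq C\tau\qquad\text{and}\qquad|w_T-E[S(T)]|\leq C\tau|X|^\lambda\quad\text{in }B_1.
\end{equation}
If $T_i\to T$, then $w_{T_i}\to w_T$ uniformly. Every limit point of $S(T_i)$ then satisfies \eqref{eq:S}, and so it equals $S(T)$. Thus $S$ is continuous and bounded, and Brouwer's theorem gives $T\in\cV$ with $T=-S(T)$. We fix this $T$ and set $u:=u_T$ and $W:=p_T+w_T$. By \eqref{eq:S},
\begin{equation}\label{eq:W}
 |W-P-\tau E[q]|\leq C\tau|X|^\lambda\qquad\text{and}\qquad|W-P|\leq C\tau|X|^{\kappa+1}\qquad\text{in }\overline{B_1}.
\end{equation}

\smallskip\noindent\emph{Step 2: $u=W$.}
The function $u-W$ is harmonic in $B_1^+$, vanishes on $\partial B_1$, and equals $(u-\tau|x|^\lambda)_+$ on $B_1'$. Suppose that it is not identically zero. Then its maximum $M$ is positive, and it is attained at some $x_\circ\in B_1'$. With $r:=|x_\circ|$, we have
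\begin{equation}\label{eq:excess}
 u\leq W+M\quad\text{in }\overline{B_1},\qquad u(x_\circ)=M+\tau r^\lambda.
\end{equation}

If $r=0$, Hopf's lemma and $W=O(|X|^\kappa)$ give $\partial_yu(0)<0$. This is impossible, since $u(0)=M>0$.

If $0<r\leq\frac12$, then \eqref{eq:W} and \eqref{eq:excess} give $u\leq P+C\tau r^{\kappa+1}+M$ in $\overline{B_r(x_\circ)}$. Let $v$ be the solution in $B_r(x_\circ)$ with boundary values $P+C\tau r^{\kappa+1}$. By comparison,
\[
 u\leq v+M\qquad\text{and}\qquad v\leq P+C\tau r^{\kappa+1}\qquad\text{in }B_r(x_\circ).
\]
We apply Lemma~\ref{lem:gain} to $r^{-\kappa}v(x_\circ+r\,\cdot\,)$, with $h=P(x_\circ/r+\cdot)$ and $\eps=C\tau r$. It gives
\[
 u(x_\circ)-M\leq v(x_\circ)\leq Cr^\kappa(\tau r)^{1+\beta}=C\tau^\beta\cdot\tau r^\lambda,
\]
which contradicts \eqref{eq:excess} for small $\tau$.

If $r>\frac12$, let $v$ be the solution in $B_2$ with boundary values $p_T$. The maximum principle in $B_2^+$ gives $v\geq p_T$, and hence $u\leq v$ in $B_1$. Since $|T|\leq C\tau$, we also have $v\leq P+C\tau$ in $B_2$. Lemma~\ref{lem:gain} in $B_1(x_\circ)$ yields $u(x_\circ)\leq C\tau^{1+\beta}$, which again contradicts \eqref{eq:excess} for small $\tau$.

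Therefore $u=W$, and the proposition follows from \eqref{eq:W}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:existence}]
Assume that $g_0(\be)=0$ for a unit vector $\be$. Let $u$ be given by Proposition~\ref{prop:jet} with $q=-(x\cdot\be)^{2m+1}$. Then $r^{-\kappa}u(r\,\cdot\,)\to P$, so the origin is a contact point of frequency $\kappa$. If $0\notin\Gam(u)$, then $u\in\cF(B_\rho)$ for some $\rho>0$. Its pressure is then analytic near the origin, and it equals $g_0+\tau q+O(|x|^{2m+2})$. At $x=t\be$ this is $-\tau t^{2m+1}+O(t^{2m+2})$, which is negative for small $t>0$. This contradicts \eqref{eq:signorini}, so (ii) implies (i).

Conversely, suppose that $g_0>0$ on $\partial B_1'$ and $r^{-\kappa}u(r\,\cdot\,)\to P$. The convergence is in $C^1$, so the pressure of $u$ is positive on $\partial B_r'$ for all small $r$. Hence $u$ vanishes on the thin space near the origin, and $0\notin\Gam(u)$.
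\end{proof}

\section{Unique continuation}\label{sec:uc}

\subsection{Complex balls}
For $z=a+ib\in\C^n$, the \emph{Lie norm} $\|z\|$ is the sum of the singular values of the real $n\times2$ matrix with columns $a$ and $b$. That is,
\begin{equation}\label{eq:lie}
 \|z\|^2=|a|^2+|b|^2+2\sqrt{|a|^2|b|^2-(a\cdot b)^2}.
\end{equation}
It is a norm on the complex vector space $\C^n$, it satisfies $|z|\leq\|z\|\leq\sqrt2|z|$, and it is the Euclidean norm on $\R^n$. We write $\LL_s:=\{z\in\C^n:\|z\|<s\}$, so that $\LL_s\cap\R^n=B_s'$.

Harmonic functions in a ball extend to the Lie ball of the same radius \cite{Hay70,Sic74}. We need the following quantitative version, proved in the Appendix, in which $K:=n+2m+3$.

\begin{lemma}\label{lem:lie}
Let $0<d<s\leq1$, and let $h\in\cF(B_s)$ with $|h|\leq A$. Then its pressure $g$ extends holomorphically to $\LL_s$, and
\[
 |\partial^\nu g|\leq C(n,m)\,A\,d^{-K}\quad\text{in }\LL_{s-d},\qquad\text{for all }|\nu|\leq2m+1.
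\]
\end{lemma}

\subsection{The defect}
For a holomorphic function $g$ in $\LL_s$ we set
\[
 \phi_g:=\frac{\partial_1^{2m-1}g}{(2m)!},\qquad
 \cD(g,s):=\sup\big\{|\partial^\nu g(z)|:\ z\in\LL_s,\ \phi_g(z)=0,\ |\nu|\leq2m-1\big\},
\]
and we call $\cD(g,s)$ the \emph{defect} of $g$. If $\psi$ is admissible, then $\phi_{\psi^{2m}}$ is the product of $\psi$ and a polynomial equal to $1$ at the origin. Hence
\begin{equation}\label{eq:zero-defect}
 \cD(\psi^{2m},s)=0\qquad\text{for all small }s.
\end{equation}

For $s\leq1$, we say that $g$ is \emph{$\eta$-regular in $\LL_s$} if it is holomorphic there, real on $B_s'$, and
\[
 |\partial^\nu(g-z_1^{2m})|\leq\eta\,s^{2m-|\nu|}\quad\text{in }\LL_s,\qquad\text{for all }|\nu|\leq2m.
\]
In this subsection, $0<\eta\leq\eta_\circ$, where $\eta_\circ\leq\frac14$ is small. Both $\eta_\circ$ and the constants $C$ depend only on $n$ and $m$.

An $\eta$-regular function satisfies $|\phi_g-z_1|\leq\eta s$ and $|\partial_i\phi_g-\delta_{i1}|\leq\eta$. Consequently, if
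\begin{equation}\label{eq:project}
 \|z\|+\rho<s\qquad\text{and}\qquad|\phi_g(z)|\leq\rho/2,
\end{equation}
then $\zeta\mapsto\zeta-\phi_g(z+\zeta\be_1)$ is a contraction of the disc $\{|\zeta|\leq\rho\}$. Its fixed point gives a point $\pi(z):=z+\zeta\be_1\in\LL_s$ with
\[
 \phi_g(\pi(z))=0\qquad\text{and}\qquad\|\pi(z)-z\|\leq\rho.
\]
Being a uniform limit of iterates, $\pi(z)$ depends holomorphically on $z$. Also, $\pi(z)=z$ if $\phi_g(z)=0$.

\begin{lemma}\label{lem:defect}
Let $g$ be $\eta$-regular in $\LL_s$.
\begin{enumerate}
\item[(i)] We have $g\geq-C\,\cD(g,s)$ in $B_s'$.
\item[(ii)] Let $\tilde g$ be holomorphic in $\LL_{s'}$, with $|\partial^\nu(g-\tilde g)|\leq\eps'$ in $\LL_{s'}$ for all $|\nu|\leq2m-1$. If $s'+2\eps'\leq s$, then $\cD(\tilde g,s')\leq\cD(g,s)+C\eps'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $x\in B_s'$. The case $\phi_g(x)=0$ is clear, and by symmetry we may assume that $\phi_g(x)>0$. Then $x_1\geq-s/4$, while $\phi_g(-\frac s2\be_1)<0$. The segment from $x$ to $-\frac s2\be_1$ thus contains a zero $x_*\in B_s'$ of $\phi_g$. We have $x=x_*+\ell\xi$, where $0<\ell\leq2$ and $\xi$ is a unit vector with $\xi_1\geq\frac16$. For small $\eta_\circ$ we have $\partial_\xi^{2m}g\geq(2m)!\,6^{-2m}-C\eta\geq0$ in $B_s'$. Taylor's formula at $x_*$ gives the claim.

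(ii) Let $z\in\LL_{s'}$ with $\phi_{\tilde g}(z)=0$. Then \eqref{eq:project} holds with $\rho=2\eps'$. Since the derivatives of $g$ up to order $2m$ are bounded by $C$, we get $|\partial^\nu\tilde g(z)|\leq|\partial^\nu g(\pi(z))|+C\eps'$ for $|\nu|\leq2m-1$.
\end{proof}

The next lemma is a three-ball inequality on the hypersurface $\{\phi_g=0\}$. It is essential that its exponent tends to $\frac12$ as $\eta\to0$, uniformly in the step $t$.

\begin{lemma}\label{lem:three}
Let $r>0$, $t\in(0,\frac14]$, $r_+:=re^{(1-\eta)t}$ and $r_-:=re^{-(1+\eta)t}$. Let $g$ be $\eta$-regular in $\LL_{r_+}$, and suppose that $\cD(g,r_\pm)\leq D_\pm$, where $D_+\geq D_->0$. Then
\[
 \cD(g,r)\leq D_+^{1-\theta}D_-^{\theta},\qquad\text{with }\theta:=\tfrac12-C\sqrt\eta.
\]
\end{lemma}

\begin{proof}
Let $C_1:=4(2+\sqrt n)$ and $\sigma:=(4C_1+1)\sqrt\eta$. We may assume that $\sigma\leq\frac12$. Consider the rectangle
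\[
 R:=\big\{w\in\C:\ -(1+\sigma)t\leq\re w\leq(1-\sigma)t,\ \ |\im w|\leq t/\sqrt\eta\,\big\}.
\]
Fix $z\in\LL_r$ with $\phi_g(z)=0$, so that $|z_1|\leq\eta r_+\leq2\eta r$. For $w\in R$ we have $e^wz\in\LL_{r_+}$ and $|e^w-1|\leq2|w|\leq4t/\sqrt\eta$. Integrating $\nabla\phi_g$ on the segment from $z$ to $e^wz$, we find
\[
 |\phi_g(e^wz)|\leq|e^w-1|\big(|z_1|+\sqrt n\,\eta|z|\big)\leq C_1\sqrt\eta\,tr=:\rho/2.
\]
Since $\rho\leq\frac12(\sigma-\eta)tr$, we have
\[
 re^{(1-\sigma)t}+\rho\leq r_+\qquad\text{and}\qquad re^{-(1+\sigma)t}+\rho\leq r_-.
\]
Hence $z(w):=\pi(e^wz)$ is well defined, continuous in $R$ and holomorphic in its interior. It takes values in $\{\phi_g=0\}\cap\LL_{r_+}$, it maps the left side of $R$ into $\LL_{r_-}$, and $z(0)=z$.

The harmonic function
\[
 \ell(w):=\frac{(1-\sigma)t-\re w}{2t}+\eta\,\frac{\re(w^2)-4t^2}{t^2}
\]
is at most $1$ on the left side of $R$, and at most $0$ on the other three sides. Thus, for $|\nu|\leq2m-1$,
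\[
 \log|\partial^\nu g(z(w))|\leq\log D_+-\ell(w)\log(D_+/D_-)\qquad\text{on }\partial R.
\]
The left-hand side is subharmonic, so the inequality also holds at $w=0$. There, $\ell(0)=\frac{1-\sigma}2-4\eta\geq\frac12-C\sqrt\eta$.
\end{proof}

\subsection{Approximation across scales}
In the rest of the section, $u$ is as in Theorem~\ref{thm:uc} and constants may depend on $u$. The Taylor coefficients of $\psi_k^{2m}$ of degree at most $2m+1$ are the same for all $k\geq\kappa+2$. For such $k$ we set
\[
 L:=2+\max_{|\nu|=2m+1}|\partial^\nu\psi_k^{2m}(0)|,\qquad\text{and we let}\quad\gamma:=\beta/4.
\]
For $s\in(0,\frac12)$ and $\eps>0$, a function $h\in\cF(B_s)$ with pressure $g$ is an \emph{$(s,\eps)$-approximation} if
\begin{align}
 |u-h|&\leq\eps^{1+\gamma}\quad\text{in }B_s,\label{eq:A1}\\
 \cD(g,s)&\leq\eps,\label{eq:A2}\\
 |\partial^\nu g|&\leq L-s\quad\text{in }\LL_s,\quad\text{for all }|\nu|=2m+1.\label{eq:A3}
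\end{align}
These conditions persist if we decrease $s$ or increase $\eps$. Let $\delta(s)$ be the infimum of the values $\eps$ for which an $(s,\eps)$-approximation exists. Then $\delta$ is nondecreasing. Taking $h=E[\psi_k^{2m}]$ with $k$ large and using \eqref{eq:zero-defect}, we see that
\begin{equation}\label{eq:flat}
 \delta(s)=O(s^j)\quad\text{as }s\downarrow0,\qquad\text{for every }j.
\end{equation}

Approximations are automatically regular. Indeed, let $h$ be an $(s,\eps)$-approximation with $\eps\leq s^{\kappa+1}$. Since $u=E[x_1^{2m}]+O(|X|^{\kappa+1})$, we have $|h-E[x_1^{2m}]|\leq Cs^{\kappa+1}$ in $B_s$. Interior estimates give $|\partial^\nu(g-z_1^{2m})(0)|\leq Cs^{2m+1-|\nu|}$ for $|\nu|\leq2m$. By \eqref{eq:A3} and Taylor's formula, there is a constant $C_2$ such that
\begin{equation}\label{eq:regular}
 g\text{ is $C_2s$-regular in }\LL_s.
\end{equation}

\begin{proposition}\label{prop:step}
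Let $N:=8K/\gamma$. There are $s_\circ,C_*>0$ with the following property. Let $s\in(0,s_\circ]$, $t\in(0,\frac14]$, and
\[
 0<a\leq(ts)^N,\qquad a^{1+\gamma/4}\leq c\leq a.
\]
If there are an $(se^t,a)$-approximation and an $(se^{-t},c)$-approximation, then
\[
 \delta(s)\leq(1+s)\,a^{1-\theta}c^\theta,\qquad\text{with }\theta:=\tfrac12-C_*\sqrt s.
\]
\end{proposition}

\begin{proof}
Let $h_+$ and $h_-$ be the two approximations, with pressures $g_+$ and $g_-$. By \eqref{eq:regular}, $g_\pm$ is $\eta_\circ$-regular in $\LL_{se^{\pm t}}$ when $s_\circ$ is small. We put
\[
 d:=ts^2\qquad\text{and}\qquad\eps':=a^{1+\gamma/2}.
\]
Since $d\geq a^{2/N}$, we have $d^{-K}\leq a^{-\gamma/4}$. Hence, for each constant $C$ below and for small $s_\circ$,
\begin{equation}\label{eq:absorb}
 Cd^{-K}\leq a^{-\gamma/2},\qquad\eps'\leq\min\{d,s^{2m+1}\},\qquad C\eps'\leq Ca^{\gamma/4}c\leq sc.
\end{equation}

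\smallskip\noindent\emph{Step 1: a better approximation of $u$.}
By Lemma~\ref{lem:defect}(i), the function $\bar h:=h_+-Ca|y|$ has nonnegative pressure $g_++Ca$ in $B_{se^t}'$. By \eqref{eq:A1}, $u\leq\bar h+(C+1)a$ in $B_{se^t}$. Regularity gives $|\nabla g_+|\leq C$ and $\partial_1^{2m}g_+\geq1$. We may therefore apply Lemma~\ref{lem:gain} in balls of radius $d$, and we obtain
\[
 u\leq Cd^{-1}a^{1+4\gamma}\leq a^{1+3\gamma}\qquad\text{in }B_{se^t-d}'.
\]
By \eqref{eq:replacement}, there is $h\in\cF(B_{se^t-d})$ with
\begin{equation}\label{eq:better}
 |u-h|\leq a^{1+3\gamma}\qquad\text{in }B_{se^t-d}.
\end{equation}
Let $g$ be its pressure.

\smallskip\noindent\emph{Step 2: comparison with $g_\pm$.}
We have $|h-h_\pm|\leq2a^{1+\gamma}$ on the common domain of $h$ and $h_\pm$. Lemma~\ref{lem:lie} and \eqref{eq:absorb} give, for $|\nu|\leq2m+1$,
\begin{equation}\label{eq:close}
 |\partial^\nu(g-g_+)|\leq\eps'\quad\text{in }\LL_{se^t-2d},\qquad|\partial^\nu(g-g_-)|\leq\eps'\quad\text{in }\LL_{se^{-t}-d}.
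\end{equation}
Since $\eps'\leq d\leq se^t-s$, it follows that $g$ satisfies \eqref{eq:A3} in $\LL_s$.

Let $\eta:=C_3s$ with $C_3:=2^{2m+1}C_2+4$, and define $r_\pm$ as in Lemma~\ref{lem:three} with $r=s$. Then $r_\pm\leq se^{\pm t}-2d$. By \eqref{eq:regular} for $g_+$, together with \eqref{eq:close} and $\eps'\leq s^{2m+1}$, the function $g$ is $\eta$-regular in $\LL_{r_+}$. Finally, Lemma~\ref{lem:defect}(ii), applied to $g_\pm$ with $\tilde g=g$, gives
\[
 \cD(g,r_+)\leq a+C\eps'\leq(1+s)a,\qquad\cD(g,r_-)\leq c+C\eps'\leq(1+s)c.
\]

\smallskip\noindent\emph{Step 3: conclusion.}
Lemma~\ref{lem:three} yields $\cD(g,s)\leq b:=(1+s)a^{1-\theta}c^\theta$, with $\theta=\frac12-C_*\sqrt s$. Since $b\geq c\geq a^{1+\gamma/4}$, we have $b^{1+\gamma}\geq a^{1+3\gamma}$. By \eqref{eq:better}, $h$ is an $(s,b)$-approximation.
\end{proof}

We can now conclude. The starting scale is chosen as in Borel's growth lemma from value distribution theory.

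\begin{proof}[Proof of Theorem~\ref{thm:uc}]
If $\delta(s)=0$ for some $s>0$, then \eqref{eq:A1} gives $u=0$ in $B_s'$. Suppose instead that $\delta>0$. Then $\Psi(\rho):=-\log\delta(e^{-\rho})$ is finite and nondecreasing for large $\rho$, and by \eqref{eq:flat},
\begin{equation}\label{eq:superlinear}
 \Psi(\rho)/\rho\to\infty\qquad\text{as }\rho\to\infty.
\end{equation}
Let $\gamma':=\gamma/16$ and $t(\rho):=e^{-\Psi(\rho)/(2N)}$.

\smallskip\noindent\emph{Step 1: a starting scale.}
There are arbitrarily large values $\rho_0$ with
\begin{equation}\label{eq:start}
 \Psi\big(\rho_0+t(\rho_0)\big)\leq(1+\gamma')\Psi(\rho_0).
\end{equation}
Otherwise, $\Psi$ would grow at least geometrically along the iteration $\rho\mapsto\rho+t(\rho)$ started at a large value. The steps would be summable, and $\Psi$ would be infinite at the limit point.

We fix a large $\rho_0$ satisfying \eqref{eq:start}, and we set
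\[
 t:=t(\rho_0),\qquad s_j:=e^{-\rho_0-jt},\qquad\Psi_j:=\Psi(\rho_0+jt),\qquad A_j:=\Psi_{j+1}-\Psi_j\geq0.
\]
We have $N\log(1/t)=\Psi_0/2\leq\Psi_j/2$, and \eqref{eq:superlinear} gives $N\log(1/s_{j+1})<\Psi_j/2$. Hence $\delta(s_j)<(ts_{j+1})^N$ for all $j\geq0$. We apply Proposition~\ref{prop:step} with $s=s_{j+1}$, $a=\xi\delta(s_j)$ and $c=\max\{\xi\delta(s_{j+2}),a^{1+\gamma/4}\}$, and we let $\xi\downarrow1$. Taking logarithms, we get
\begin{equation}\label{eq:recursion}
 \min\{A_j+A_{j+1},\,4\gamma'\Psi_j\}\leq(2+C\sqrt{s_j})(A_j+s_j),
\end{equation}
where $C$ does not depend on $j$ or $\rho_0$.

\smallskip\noindent\emph{Step 2: the increments are bounded.}
We claim that $A_j\leq\gamma'\Psi_j$ for all $j$. For $j=0$ this is \eqref{eq:start}. Assume it for some $j$. As $\rho_0$ is large, the right-hand side of \eqref{eq:recursion} is at most $3(\gamma'\Psi_j+1)<4\gamma'\Psi_j$. The minimum is thus attained by the first term, and so
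\begin{equation}\label{eq:increments}
 A_{j+1}+1\leq(1+C'\sqrt{s_j})(A_j+1).
\end{equation}
We may assume that $C'\sqrt{s_0}\leq\gamma'/2$. If $A_j\geq1$, then
\[
 A_{j+1}\leq A_j+\gamma'A_j\leq\gamma'\Psi_j+\gamma'A_j=\gamma'\Psi_{j+1}.
\]
If $A_j<1$, then $A_{j+1}\leq2\leq\gamma'\Psi_{j+1}$. This proves the claim, and with it \eqref{eq:increments} for all $j$.

Since $\sum_j\sqrt{s_j}<\infty$, the sequence $A_j$ is bounded. Hence $\Psi_j=O(j)$, which contradicts \eqref{eq:superlinear}.
\end{proof}

\section{The size of the odd-frequency set}\label{sec:size}

Let $u$ be a solution in $B_1$ with $0\in\Gam_\kappa(u)$. After rescaling, we may assume that $u$ is bounded. Let $\cZ$ be the set of contact points of $u$ with frequency at least $\kappa$. We will find a two-dimensional plane that contains no tangent direction of $\cZ$ at the origin.

\subsection{The first obstruction}
We begin with the case of a two-dimensional blow-up.

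\begin{proposition}\label{prop:obstruction}
Suppose that the blow-up of $u$ at the origin is $E[x_1^{2m}]$. Then there are an admissible polynomial $\psi$ and a homogeneous polynomial $q$ of degree $k\geq2m+1$, not divisible by $x_1^{2m-1}$, such that
\[
 u=E[\psi^{2m}+q]+o(|X|^{k+1}).
\]
\end{proposition}

\begin{proof}
Let $\lambda_*$ be the supremum of the exponents $\lambda$ such that
\begin{equation}\label{eq:order}
 u=E[\psi^{2m}]+O(|X|^\lambda)
\end{equation}
for some admissible $\psi$. By Theorem~\ref{thm:known}, $\lambda_*>\kappa$. Since $0\in\Gam(u)$, Theorem~\ref{thm:uc} gives $\lambda_*<\infty$. We choose $\kappa<\lambda<\lambda_*<\lambda'$ so that $\lambda'\leq\lambda+\beta(\lambda-\kappa)$ and $[\lambda,\lambda']\setminus\{\lambda_*\}$ contains no integer. We then take $\psi$ satisfying \eqref{eq:order}.

For small $r=|x|>0$ we apply Lemma~\ref{lem:gain} in $B_1$ to $r^{-\kappa}u(x+r\,\cdot\,)$, with $h=r^{-\kappa}E[\psi^{2m}](x+r\,\cdot\,)$ and $\eps=Cr^{\lambda-\kappa}$. Its hypotheses hold uniformly because $\psi$ is admissible. We obtain
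\[
 u(x)\leq C|x|^{\kappa+(1+\beta)(\lambda-\kappa)}\leq C|x|^{\lambda'}
\]
on the thin space near the origin. By Lemma~\ref{lem:taylor}, there is a polynomial $q$ of degree less than $\lambda'-1$ with
\[
 u=E[\psi^{2m}+q]+O(|X|^{\lambda'}).
\]
We have $q\neq0$ because $\lambda'>\lambda_*$, and $E[q]=O(|X|^\lambda)$ by \eqref{eq:order}. Hence $\lambda_*$ is an integer, and $q$ is homogeneous of degree $k:=\lambda_*-1\geq2m+1$.

Suppose that $q=x_1^{2m-1}\tilde q$. Then $\tilde q$ has degree $k-2m+1\geq2$. Thus $\tilde\psi:=\psi+\tilde q/(2m)$ is admissible, and $\tilde\psi^{2m}=\psi^{2m}+q+O(|x|^{k+1})$. So \eqref{eq:order} holds for $\tilde\psi$ with the exponent $\min\{\lambda',k+2\}>\lambda_*$, a contradiction.
\end{proof}

\subsection{Nearby points}
To use this expansion, we need estimates at the other points of $\cZ$ that hold at all scales.

\begin{lemma}\label{lem:uniform}
For every $\mu>0$ there is $r_\circ>0$ such that $|\{u>0\}\cap B_r'(x)|\leq\mu r^n$ for all $x\in\cZ\cap B_{r_\circ}'$ and all $r\leq r_\circ$.
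\end{lemma}

\begin{proof}
Let $x_\ell\in\cZ$ with $x_\ell\to0$, and let $r_\ell\to0$. For fixed $R>0$ and $\rho\in(0,\frac12)$, and for large $\ell$,
\[
 \kappa\leq N(Rr_\ell,u,x_\ell)\leq N(\rho,u,x_\ell)\to N(\rho,u,0).
\]
Letting $\rho\downarrow0$, we get $N(Rr_\ell,u,x_\ell)\to\kappa$ for every $R$. We normalize $u(x_\ell+r_\ell\,\cdot\,)$ in $L^2(\partial B_1)$. A subsequence then converges in $C^1$ to a nonzero $\kappa$-homogeneous solution. By Theorem~\ref{thm:known}, the pressure of the limit is positive almost everywhere. Since $u$ vanishes where its pressure is positive, $r_\ell^{-n}|\{u>0\}\cap B_{r_\ell}'(x_\ell)|\to0$ along the subsequence. The lemma follows by contradiction.
\end{proof}

\begin{lemma}\label{lem:stability}
There are $\mu_\circ,C>0$, depending only on $n$ and $m$, with the following property. Let $v$ be a bounded solution in $B_1$ with $v=O(|X|^\kappa)$ and $|\{v>0\}\cap B_r'|\leq\mu_\circ r^n$ for all $r\leq1$. Let $G\geq0$ be a polynomial with $G=O(|x|^{2m})$. Then
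\[
 |v-E[G]|\leq C\,\|v-E[G]\|_{L^\infty(B_1)}\,|X|^{\kappa-\frac12}\qquad\text{in }B_1.
\]
\end{lemma}

\begin{proof}
Let $\lambda:=\kappa-\frac12$, $w:=v-E[G]$ and $\eps:=\|w\|_{L^\infty(B_1)}$. Since $w=O(|X|^\kappa)$, the quantity $A:=\sup_{B_1\setminus\{0\}}|w|/|X|^\lambda$ is finite. For $0<|x|\leq\frac12$, Lemma~\ref{lem:density} in $B_{|x|}(x)$ gives
\[
 0\leq w(x)=v(x)\leq C\mu_\circ^{1/(n+1)}A|x|^\lambda.
\]
For $|x|>\frac12$ we have $|w(x)|\leq C\eps|x|^\lambda$. We now apply Lemma~\ref{lem:taylor}, in which $T=0$ by uniqueness. It yields $A\leq C\eps+C\mu_\circ^{1/(n+1)}A$, and hence $A\leq2C\eps$ for small $\mu_\circ$.
\end{proof}

\subsection{Tangent directions}
A unit vector $\omega$ is a \emph{tangent direction} of $\cZ$ at the origin if $x_\ell/|x_\ell|\to\omega$ for some sequence $x_\ell\in\cZ\setminus\{0\}$ with $x_\ell\to0$.

\begin{proposition}\label{prop:plane}
There is a two-dimensional linear subspace $\Pi\subset\R^n$ that contains no tangent direction of $\cZ$ at the origin.
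\end{proposition}

\begin{proof}
Let $P=E[g_0]$ be the blow-up at the origin. Let $\omega$ be a tangent direction, with associated sequence $x_\ell$. We set $r_\ell:=|x_\ell|$ and $u_\ell(X):=r_\ell^{-\kappa}u(x_\ell+r_\ell X)$.

\smallskip\noindent\emph{Step 1: invariance of the blow-up.}
By \eqref{eq:growth}, $|u_\ell|\leq C|X|^\kappa$ in $B_1$, uniformly in $\ell$. Since $u_\ell\to P(\omega+\cdot)$, the polynomial $g_0(\omega+\cdot)$ has no terms of degree less than $2m$. It therefore equals $g_0$. That is, $\omega$ belongs to the linear subspace
\[
 S:=\{\xi\in\R^n:g_0(\xi+\cdot)=g_0\}.
\]
If $\dim S\leq n-2$, any plane $\Pi\subset S^\perp$ has the required property. Otherwise, after rotating and multiplying $u$ by a positive constant, we have $g_0=x_1^{2m}$ and $\omega_1=0$. We assume this from now on, and we take $\psi$, $q$ and $k$ from Proposition~\ref{prop:obstruction}.

\smallskip\noindent\emph{Step 2: $\partial_1^jq(\omega)=0$ for $0\leq j\leq2m-2$.}
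Let $\eps_\ell:=r_\ell^{k-2m}$ and $\psi_\ell(x):=r_\ell^{-1}\psi(x_\ell+r_\ell x)$. Then $\psi_\ell\to x_1$, and
\[
 u_\ell=E[\psi_\ell^{2m}]+\eps_\ell E[q(\omega+\cdot)]+o(\eps_\ell)\qquad\text{uniformly in }B_1.
\]
Let $b_\ell:=\psi_\ell(0)\to0$ and $G_\ell:=(\psi_\ell-b_\ell)^{2m}$. We have $\psi_\ell^{2m}-G_\ell=b_\ell\big(2m\,x_1^{2m-1}+o(1)\big)$, where $o(1)$ is a polynomial of bounded degree whose coefficients tend to zero. Along a subsequence, therefore,
\[
 \frac{u_\ell-E[G_\ell]}{|b_\ell|+\eps_\ell}\to E\big[2mb\,x_1^{2m-1}+c\,q(\omega+x)\big]\qquad\text{uniformly in }B_1,
\]
for some constants with $|b|+|c|=1$.

By Lemma~\ref{lem:uniform}, for large $\ell$ we can apply Lemma~\ref{lem:stability} to $u_\ell$ and $G_\ell$. It shows that the limit is $O(|X|^{\kappa-1/2})$. Hence $2mb\,x_1^{2m-1}+c\,q(\omega+x)$ has no terms of degree less than $2m$. If $c=0$, this forces $b=0$, which is impossible. Thus $c\neq0$, and the claim follows from the coefficients of $x_1^j$, $j\leq2m-2$.

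\smallskip\noindent\emph{Step 3: the plane.}
Since $q$ is not divisible by $x_1^{2m-1}$, there are $j\leq2m-2$ and a unit vector $\be\perp\be_1$ with $\partial_1^jq(\be)\neq0$. By homogeneity, $\partial_1^jq(-\be)\neq0$ as well. The only unit vectors of $\Pi:=\operatorname{span}\{\be_1,\be\}$ with vanishing first coordinate are $\pm\be$. By Steps 1 and 2, $\Pi$ contains no tangent direction.
\end{proof}

It remains to apply a standard cone criterion for rectifiability; compare \cite[Lemma~15.13]{Mat95}.

\begin{proof}[Proof of Theorem~\ref{thm:size}]
It suffices to consider $\Gam_\kappa(u)$ for a fixed $m$. Let $x\in\Gam_\kappa(u)$. By Proposition~\ref{prop:plane} and compactness of the unit sphere, there are a two-dimensional subspace $\Pi$ and an integer $j\geq1$ such that
\begin{equation}\label{eq:cone}
 \operatorname{dist}(\bar x-x,\Pi)\geq|\bar x-x|/j\qquad\text{for all }\bar x\in\Gam_\kappa(u)\cap B_{1/j}'(x).
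\end{equation}
If $n=2$, then $\Pi=\R^2$, and \eqref{eq:cone} says that $x$ is isolated.

In general, after increasing $j$ we may take $\Pi$ in a fixed countable dense family of planes. Hence $\Gam_\kappa(u)$ is a countable union of sets of diameter less than $1/j$, on each of which \eqref{eq:cone} holds with fixed $\Pi$ and $j$. On such a set, the orthogonal projection onto $\Pi^\perp$ is injective and has a Lipschitz inverse. The set is thus contained in a Lipschitz graph over the $(n-2)$-dimensional space $\Pi^\perp$.
\end{proof}

\appendix

\section{Two lemmas on harmonic functions}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:taylor}]
Let $k:=\lfloor\lambda\rfloor$ and $r_j:=2^{-j}$. By \eqref{eq:replacement}, there are $h_j\in\cF(B_{r_j})$ with $|w-h_j|\leq Ar_j^\lambda$ in $B_{r_j}$. Put $v_0:=h_0$ and $v_j:=h_j-h_{j-1}$, so that $|v_j|\leq CAr_j^\lambda$ in $B_{r_j}$. Let $Q_j$ be the Taylor polynomial of degree $k$ at the origin of the odd reflection of $v_j$. By interior estimates, its coefficients of degree $i$ are bounded by $CAr_j^{\lambda-i}$, and $|v_j-Q_j|\leq CAr_j^{\lambda-k-1}|X|^{k+1}$ in $B_{r_j}^+$.

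The series $Q:=\sum_jQ_j$ thus converges to a harmonic polynomial that is odd in $y$. In $\{y\geq0\}$ it equals $E[T]$, where $\deg T\leq k-1$ and the coefficients of $T$ are bounded by $CA$. If $y>0$ and $r_{J+1}\leq|X|<r_J$, summing geometric series gives
\[
 |w-Q|\leq|w-h_J|+\sum_{j\leq J}|v_j-Q_j|+\sum_{j>J}|Q_j|\leq CA|X|^\lambda.
\]
Uniqueness holds because a polynomial of degree less than $\lambda$ that is $O(|X|^\lambda)$ in $B_1^+$ is zero.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:lie}]
We use the norm \eqref{eq:lie} in $\C^{n+1}$, which restricts to the Lie norm of $\C^n\times\{0\}$, and we write $z^2:=\sum_iz_i^2$. Suppose that $z=a+ib$ and $(z-\xi)^2=0$ for a real vector $\xi$. Then $|\xi-a|=|b|$ and $(\xi-a)\cdot b=0$. Hence
\[
 |\xi|^2=|a|^2+|b|^2+2a\cdot(\xi-a)\leq\|z\|^2.
\]
Now let $|\xi|=s$ and $0<\|z\|<s$. The polynomial $\zeta\mapsto(\zeta z-\xi)^2$ has degree at most two, it equals $s^2$ at $\zeta=0$, and by the above it has no zeros with $|\zeta|<s/\|z\|$. Factoring it and evaluating at $\zeta=1$, we get
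\[
 |(z-\xi)^2|\geq(s-\|z\|)^2.
\]
The set $\{\|z\|<s\}$ is convex, so the Poisson kernel $c_ns^{-1}(s^2-z^2)\big((z-\xi)^2\big)^{-(n+1)/2}$ of $B_s$ extends holomorphically to it. The odd reflection of $h$ is the Poisson integral of a function bounded by $A$. It therefore extends holomorphically to $\{\|z\|<s\}$, and it is bounded by $CAd^{-n-1}$ on $\{\|z\|<s-d/2\}$. Cauchy's estimates for its derivatives of order at most $2m+2$ complete the proof.
\end{proof}

\end{document}
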